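\documentclass{amsart}

\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\d{\delta_p}
\def\dd{\delta_q}
\def\D{\{\d,\dd\}}
\def\wh{\widehat{\phantom{p}}}
\def\ra{\rightarrow}
\def\bZ{{\mathbb Z}}
\def\bQ{{\mathbb Q}}
\def\bR{{\mathbb R}}
\def\bC{{\mathbb C}}
\def\bF{{\mathbb F}}
\def\bG{{\mathbb G}}
\def\bH{{\mathbb H}}
\def\bP{{\mathbb P}}
\def\bS{{\mathbb S}}
\def\bX{{\mathbb X}}
\def\Qb{\overline{\mathbb Q}}
\def\Kb{\overline{K}}
\def\cO{{\mathcal O}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cS{{\mathcal S}}
\def\cV{{\mathcal V}}
\def\cF{{\mathcal F}}
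\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}
\def\Gal{\operatorname{Gal}}
\def\Aut{\operatorname{Aut}}
\def\Frac{\operatorname{Frac}}
\def\tr{\operatorname{tr}}

\begin{document}

\title[Arithmetic differential invariants]{Arithmetic differential invariants and uniformization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Buium's conjecture that a correspondence with an infinite orbit, on a curve over a number field, has a non-trivial quotient in $\delta$-geometry at almost all primes exactly when it comes from a spherical, flat, or hyperbolic uniformization. For the ``only if'' part one good prime suffices, and the invariant may be any arithmetic partial differential equation in the sense of Buium and Simanca. For the ``if'' part we construct invariants in all three geometries, including Shimura curves over arbitrary totally real fields.
\end{abstract}

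\maketitle

\section{Introduction}

In this paper we determine which algebraic curves, equipped with a correspondence, carry an invariant arithmetic differential equation. In Buium's theory \cite{char,book}, numbers are differentiated with respect to a prime $p$ by means of the Fermat quotient operator $\d$. Buium and Simanca \cite{pde} coupled $\d$ with an ordinary derivation $\dd$, regarded as a time derivative, and discovered canonical evolution equations on $\bG_a$, $\bG_m$ and elliptic curves. In \cite{pde2} they found others on modular curves. All these equations are compatible with a correspondence: multiplication by an integer on the groups, and a Hecke correspondence on the modular curves.

The conjecture that guides the monograph \cite{book} says that equations in $\d$ can have such a compatibility if and only if the correspondence comes from an analytic uniformization. We prove this, and we prove it for the partial differential equations of \cite{pde} as well. Our argument uses the time derivative even when the given equation involves only $\d$.

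We first recall the analytic situation, and then describe the arithmetic concepts, problems and results.

\subsection{Invariants in analysis}
A correspondence $\bX$ is a pair of finite maps $\sigma_1,\sigma_2:Y\ra X$ of smooth projective curves. Its orbits are the classes of the equivalence relation generated by $\sigma_1(y)\sim\sigma_2(y)$. If there is an infinite orbit, then every rational function with $\sigma_1^*f=\sigma_2^*f$ is constant, and the quotient of $X$ in algebraic geometry is a point.

Let $\bS$ be the Riemann sphere, the complex plane, or the upper half plane $\bH$. Suppose that, up to finitely many points, $X=\Gamma\backslash\bS$ for a discrete group $\Gamma$, and that $\bX$ is induced by automorphisms of $\bS$. One then says that $\bX$ has an {\it analytic uniformization}, which is spherical, flat, or hyperbolic respectively. Such a correspondence has differential invariants. Indeed, if $z$ is the coordinate on $\bS$ and $q\mapsto x(q)$ is a path in $X$, the Schwarzian derivative of $z(x(q))$ does not change when the path is moved by the correspondence.

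\subsection{Invariants in arithmetic}

\subsubsection{Main concepts}
Let $\bX$ be defined over a number field, and fix a dense open set $U\subset X$. At almost every place, $\bX$ and $U$ give objects over the completion $R$ of the maximal unramified extension of $\bZ_p$. Let $\phi(x)=x^p+p\d x$ be the Frobenius lift. For a {\it weight} $w\in W=\bZ[\phi]$, a {\it $\d$-section} of weight $w$ on $U$ is given, in a local coordinate $t$, by an expression
$$f(t,\d t,\ldots,\d^rt)\,(dt)^{-w},$$
where $f$ is a $p$-adic limit of regular functions. Let $W_+$ be the set of weights with non-negative coefficients. The invariant sections with non-zero weights in $W_+$ form a graded ring, which is the homogeneous coordinate ring of the quotient of $U$ by $\bX$ in $\delta$-geometry \cite{book,calc}. The quotient is {\it non-trivial} if it has a non-constant function, that is, if there are two independent invariant sections of the same weight.

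More generally, a {\it meromorphic $\D$-function} on $U$ is locally a ratio of two functions on the partial differential jet spaces of \cite{pde}. It may involve all the mixed derivatives $\d^i\dd^jt$.

\subsubsection{Main problems}
Buium's conjecture \cite{book,smf} has two halves:
\begin{enumerate}
\item[1.] A correspondence with an analytic uniformization has a non-trivial quotient at almost all places.
\item[2.] Up to commensurability, no other correspondence with an infinite orbit has this property.
\end{enumerate}

The first half is established in \cite{book} for three families: actions of $SL_2(\bZ_p)$ on the projective line, rational maps with flat orbifold (cf.\ also \cite{bz}), and Hecke correspondences on modular curves and on Shimura curves over $\bQ$. Differential modular forms over totally real fields are studied in \cite{ban,bansa}, and the Siegel case in \cite{bb,bv}.

The second half was known only for special classes, the main one being that of rational maps of $\bP^1$. There one passes from an invariant section to an invariant pluricanonical form modulo $p$, and Buium \cite{forms} classified the maps having such forms for infinitely many $p$. Saha \cite{saha} bounded the number of zeros and poles of these forms when $\deg\sigma_1\neq\deg\sigma_2$. He also observed that for Hecke correspondences this number grows with $p$. This growth is the obstacle to treating general correspondences by reduction modulo $p$.

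\subsubsection{Main results}
We say that $\bX$ {\it covers} $\bX_0$ if there are finite surjections $X\ra X_0$ and $Y\ra Y_0$ commuting with $\sigma_1$ and $\sigma_2$. This turns out to be the relevant form of commensurability. A place is {\it good} for $U$ if $\bX$ has good reduction there, and each infinite orbit through a branch point of $\sigma_1$ or $\sigma_2$ has a point that reduces into $U$. Almost all places are good.

\begin{theorem}\label{main}
Let $\bX$ be a correspondence with an infinite orbit over a number field $F\subset\bC$. The following are equivalent:
\begin{enumerate}
\item[1)] $\bX_{\bC}$ covers a correspondence that has an analytic uniformization.
\item[2)] There are a dense open set $U\subset X$ and a weight $0\neq w\in W_+$ such that, at almost all places, $U$ carries two invariant $\d$-sections of weight $w$ that are linearly independent modulo $p$.
\item[3)] Some dense open set $U$ carries, at one good place, a non-zero invariant $\d$-section of non-zero weight.
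\item[4)] Some dense open set $U$ carries, at one good place, a non-constant invariant meromorphic $\D$-function.
\end{enumerate}
\end{theorem}

The equivalence of 1) and 2) gives both halves of the conjecture. The other equivalences go beyond it. An invariant at a single good prime, of any order, forces invariants at almost all primes. Also, the time derivative creates no new examples: apart from the curves treated in \cite{pde,pde2}, invariant arithmetic partial differential equations arise only from the projective line and from Shimura curves.

The main step is the implication from 4) to 1), and it takes place in characteristic zero. The time derivative splits into components, one for each power of $\phi$, and each component preserves invariants. Applying one component repeatedly to an invariant, and taking a linear combination of the resulting Fr\'echet symbols, we eliminate all powers of $\phi$ but one. What remains is an ordinary linear differential operator on vector fields, with $p$-adic meromorphic coefficients, which is preserved by $\bX$. It has finitely many singular points on each relevant orbit, and away from them no iterate of $\bX$ can ramify. A group theoretic argument turns this finiteness into an orbifold structure on a quotient of $X$.

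Several ideas are borrowed. Linearizing differential invariants to obtain an equation for vector fields goes back to Lie; for ordinary derivations and rational maps, the analogue of the conjecture is a theorem of Casale \cite{casale}. The graph of the generic orbit and its automorphism group were introduced by Krishnamoorthy \cite{kr}. Lemma \ref{graph} is a variant of Dietzmann's lemma, and is close to results of Trofimov \cite{trof}. The implication from 1) to 2) is obtained by carrying out the constructions of \cite{char,difmod,bb,book} in sufficient generality.

\subsection{Concluding remarks}
Two questions are left open. Buium also predicts a finer property of the quotients, namely that they are $\delta$-rational; we prove that they are non-trivial, but do not determine their function fields. Secondly, one may ask whether the converse survives when the invariant is allowed essential singularities on an arbitrary finite set of residue discs, depending on $p$. We prove that it does when $\deg\sigma_1\neq\deg\sigma_2$ (Corollary \ref{unequal}). In general our argument does not reach such discs if they form a finite orbit modulo $p$, as the supersingular discs do.

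The table lists the sources of our invariants. In it, $\varphi$ is a fixed power of $\phi$.

\medskip
\begin{center}
\begin{tabular}{||c|c|c||}\hline\hline
finite cover of $\Gamma\backslash\bS$ & invariants built from & weight\\ \hline
$\bP^1$ or $\bG_a$ & cross ratio & $(1+\varphi)(1+\varphi^2)$\\ \hline
$\bG_m$ or elliptic curve & $\d$-characters & $1$\\ \hline
modular or Shimura curve & crystalline cross ratio & $(1+\varphi)(1+\varphi^2)$\\ \hline
\end{tabular}
\end{center}
\medskip

\subsection{Plan of the paper}
The definitions are collected in \S 2. In \S 3 we characterize the correspondences that cover a uniformized one by a condition on ramification. In \S 4 we derive that condition from the existence of an invariant. In \S 5 and \S 6 we construct invariants in the spherical, flat and hyperbolic cases. Theorem \ref{main} and its complements are deduced in \S 7.

\section{Main concepts}

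In this section we define correspondences and their invariants, and recall what we need about jet spaces. Throughout, $p$ is an odd prime and $R=R_p$ is the completion of the maximal unramified extension of $\bZ_p$. We write $K=K_p$ for its fraction field, $k$ for its residue field, and $\phi$ for its Frobenius lift.

\subsection{Correspondences}

\begin{definition}
A {\it correspondence} over a field of characteristic zero, or over $R$, is a tuple $\bX=(X,Y,\sigma_1,\sigma_2)$. Here $X$ and $Y$ are smooth projective curves, $X$ is geometrically connected, and the maps $\sigma_1,\sigma_2:Y\ra X$ are finite and generically \'etale on every fiber. We say that $\bX$ {\it covers} $\bX_0$ if there are finite surjections $\pi:X\ra X_0$ and $Y\ra Y_0$ commuting with $\sigma_1$ and $\sigma_2$.
\end{definition}

We allow $Y$ to be disconnected, so that actions of finitely generated groups are included. For an algebraically closed field $\Omega$ over the base, we make $X(\Omega)$ into a graph of bounded valency by joining $\sigma_1(y)$ to $\sigma_2(y)$ for each $y\in Y(\Omega)$. The connected components are the {\it orbits}. We say that $\bX$ {\it has an infinite orbit} if the orbit of a geometric generic point is infinite. If it is finite, then all orbits are finite, by specialization. A {\it branch point} is a critical value of $\sigma_1$ or $\sigma_2$.

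\begin{definition}
An {\it analytic uniformization} of a correspondence over $\bC$ consists of the following.
\begin{enumerate}
\item[1)] A surface $\bS\in\{\bP^1(\bC),\bC,\bH\}$, a properly discontinuous group $\Gamma\subset\Aut(\bS)$, of finite covolume if $\bS=\bH$, and an identification of $\Gamma\backslash\bS$ with the complement of a finite set in $X$.
\item[2)] For each component $Y_j$ of $Y$, an element $\tau_j\in\Aut(\bS)$, a group $\Gamma_j$ of finite index in both $\Gamma$ and $\tau_j^{-1}\Gamma\tau_j$, and an identification of $\Gamma_j\backslash\bS$ with the complement of a finite set in $Y_j$, under which $\sigma_1$ and $\sigma_2$ are induced by the identity and by $\tau_j$.
\end{enumerate}
\end{definition}

\subsection{Jet spaces}
We view $R$ as a $\D$-ring with $\dd=0$. A {\it chart} $(U,t)$ of a smooth curve over $R$ is an affine open set $U$ with irreducible special fiber, together with an \'etale coordinate $t$. By \cite[\S 3]{pde}, the ring of functions on the $\D$-jet space $J^r(U)$ is
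$$\cO^r(U)=\cO(U)[\d^i\dd^jt\mid 1\leq i+j\leq r]\wh ,$$
where the hat denotes $p$-adic completion and the $\d^i\dd^jt$ are indeterminates. The ring homomorphism $\phi$ and the derivation $\dd$ map $\cO^r(U)$ to $\cO^{r+1}(U)$, and for an \'etale map $V\ra U$ one has
\begin{equation}\label{etale}
J^r(V)=J^r(U)\times_{\hat U}\hat V .
\end{equation}
Keeping only the variables with $j=0$ gives Buium's ring $\cO^r_p(U)$, for which \eqref{etale} holds as well. These rings are Noetherian domains in which $p$ is prime. We let $\cM(U)$ be the fraction field of $\bigcup_r\cO^r(U)$.

Put $t_{ij}=\phi^i\dd^jt$. This is $p^i\d^i\dd^jt$ plus a polynomial in the $\d^l\dd^jt$ with $l<i$. Hence the $dt_{ij}$ with $i+j\leq r$ are a basis of the continuous differentials of the affinoid algebra $\cO^r(U)[1/p]$. We denote by $\partial_{ij}$ the dual derivations of $\cM(U)$. By a {\it continuous derivation} we mean a possibly infinite combination $\sum c_{ij}\partial_{ij}$ with $c_{ij}\in\cM(U)$; this notion does not depend on $t$. Taylor expansion at a point shows that the common kernel of the $\partial_{ij}$ is $K$.

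\begin{definition}
Let $\bX$ be a correspondence over $R$, and let $U\subset X$ be an open set meeting the special fiber. A {\it meromorphic $\D$-function} on $U$ is a compatible family of elements of $\cM(U')$, for the charts $(U',t)$ of $U$. A {\it $\d$-section} of weight $w\in W$ is a family of elements $f_t\in\cO^r_p(U')$ such that $f_s=(ds/dt)^wf_t$ on overlaps. We write $f=f_t\,(dt)^{-w}$. A function or section $f$ is {\it invariant} if $\sigma_1^*f=\sigma_2^*f$ on every chart of $Y$ that both maps send, in an \'etale way, into a chart of $U$.
\end{definition}

Here $g^w=\prod\phi^i(g)^{a_i}$ for $w=\sum a_i\phi^i$, and we use the same notation for sections. Since restriction to a smaller chart is injective, invariance can be tested on one chart of each component of $Y$.

\begin{lemma}\label{secfun}
If $U$ carries a non-zero invariant $\d$-section $f$ of weight $w\neq0$, then it carries a non-constant invariant meromorphic $\D$-function.
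\end{lemma}

\begin{proof}
Since $\dd s=(ds/dt)\dd t$, the quotient $f_t/(\dd t)^w$ is independent of $t$, and is invariant. It is not constant because $f_t$ does not involve the variables $t_{i1}$.
\end{proof}

\begin{definition}
An open set $U\subset X$ meeting the special fiber is {\it large} if every infinite orbit in $X(\Kb)$ that contains a branch point also contains a point whose reduction lies in $U$.
\end{definition}

There are finitely many branch points, and any finite subset of $U(k)$ lies in a chart. So a large open set contains a large chart.

Now let $\bX$ and a dense open set $U\subset X$ be defined over a number field $F$, and spread them out over a ring $\cO_F[1/N]$. By a {\it place} we mean an embedding $\wp:F\ra K_p$ with $p\nmid 2N$; the finitely many ramified primes are thus ignored. Base change gives $\bX_\wp$ and $U_\wp$ over $R_p$. The place is {\it good} if $\bX_\wp$ is a correspondence over $R_p$ and $U_\wp$ is large.

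\begin{lemma}\label{good}
Almost all places are good.
\end{lemma}

\begin{proof}
The first condition clearly holds almost everywhere. Each of the finitely many infinite orbits through a branch point contains a point of $U(\Qb)$, and that point is integral at almost all places.
\end{proof}

\section{Correspondences and orbifolds}

In this section we show that a correspondence covers a uniformized one precisely when its iterates are unramified outside a fixed finite set. We work over an algebraically closed field $C$ of characteristic zero.

Let $\Pi=\bigcup_nC((u^{1/n}))$ be the field of Puiseux series. An {\it arc} on $X$ is a point $\xi\in X(\Pi)\setminus X(C)$, that is, an embedding $C(X)\ra\Pi$. It has a {\it center} $\xi(0)\in X(C)$. We write $C((\xi))$ for the closure in $\Pi$ of the image of $C(X)$. Thus $C((\xi))=C((s))$, where $s$ is the image of a local parameter at the center. The field $\Pi$ is an algebraic closure of $C((\xi))$, and contains exactly one extension of it of each degree. Every path in the graph $X(C)$ starting at $\xi(0)$ lifts to a path in $X(\Pi)$ starting at $\xi$.

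\begin{definition}
A correspondence is {\it finitely ramified} if there is a finite set $B\subset X(C)$ such that $C((\xi))=C((\xi'))$ whenever $\xi$ and $\xi'$ are arcs in the same orbit with centers outside $B$.
\end{definition}

\begin{remark}\label{field}
If $\bX$ becomes finitely ramified over a larger algebraically closed field $C'$, with finite set $B'$, then it is finitely ramified over $C$, with $B=B'\cap X(C)$. This is because $C'((s))\cap\Pi=C((s))$ for $s\in\Pi$ of positive valuation.
\end{remark}

\begin{definition}
We call $\bX$ an {\it orbifold correspondence} if there are functions $\nu$ on $X(C)$ and $\tilde\nu$ on $Y(C)$, with values in $\{1,2,\ldots,\infty\}$ and equal to $1$ almost everywhere, such that
\begin{equation}\label{orb}
\nu(\sigma_a(y))=e_a(y)\,\tilde\nu(y),\qquad y\in Y(C),\quad a=1,2.
\end{equation}
Here $e_a(y)$ is the ramification index of $\sigma_a$ at $y$. The points where $\nu$ or $\tilde\nu$ is infinite are the {\it cusps}.
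\end{definition}

\begin{lemma}\label{unif}
A correspondence over $\bC$ is an orbifold correspondence if and only if it has an analytic uniformization. Given $\nu$, one can arrange that $\Gamma\backslash\bS$ is the complement of the cusps, and that $\bS\ra X$ is branched only where $\nu>1$.
\end{lemma}

\begin{proof}
Given a uniformization, let $\nu$ and $\tilde\nu$ be the orders of the stabilizers in $\Gamma$ and $\Gamma_j$, with the value $\infty$ at the missing points.

Conversely, remove the cusps. Then \eqref{orb} says that both $\sigma_a$ are coverings of orbifolds. Let $\bS$ be the Riemann surface underlying the universal orbifold cover of $(X,\nu)$ \cite[Ch.\ 13]{thurston}, and let $\Gamma$ be the group of deck transformations. The surface $\bS$ is simply connected. If it is $\bH$, then $\Gamma$ has finite covolume, because the orbifold is of finite type. Each of $\sigma_1$ and $\sigma_2$ identifies the universal cover of $(Y_j,\tilde\nu)$ with that of $(X,\nu)$, and the two identifications differ by an automorphism $\tau_j$.
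\end{proof}

\begin{lemma}\label{graph}
Let a group $G$ act on a connected graph $\cV$ of bounded valency, and let $\rho\geq0$. Let $\Sigma$ be the set of $g\in G$ such that every vertex is within distance $\rho$ of a vertex fixed by $g$. Then $\Sigma$ generates a normal subgroup $N$ whose orbits are finite.
\end{lemma}

\begin{proof}
The set $\Sigma$ is stable under inversion and conjugation. For $g\in\Sigma$, every vertex lies in a ball of radius $\rho$ preserved by $g$. So $g$ moves each vertex by at most $2\rho$, and there is an integer $m\geq1$, independent of $g$, such that $g^m$ acts trivially.

Fix a vertex $v$. The elements of $\Sigma$ have only finitely many restrictions, say $c$, to the ball of radius $2\rho m$ about $v$. Write a vertex of $Nv$ as $g_1\cdots g_nv$, with $g_i\in\Sigma$ and $n$ minimal. If $n>c(m-1)$, then $m$ of the factors have the same restriction to this ball. Using $gh=(ghg^{-1})g$, we can move these $m$ factors to the right end of the word, without changing them or the length of the word. Their product sends $v$ to $g^mv=v$, where $g$ is any one of them. They can therefore be deleted, contradicting minimality. Hence $n\leq c(m-1)$, and $Nv$ is bounded.
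\end{proof}

\begin{theorem}\label{class}
A correspondence over $C$ is finitely ramified if and only if it covers an orbifold correspondence.
\end{theorem}

\begin{proof}
Suppose that $\bX$ covers an orbifold correspondence $\bX_0$ by $\pi$. For an arc $\zeta$ on $X_0$ whose center is not a cusp, consider the extension of $C((\zeta))$ of degree $\nu(\zeta(0))$. By \eqref{orb} this field is constant along the orbit of $\zeta$. So we may take for $B$ the set of points where $\pi$ ramifies or $\nu\circ\pi\neq1$.

Conversely, suppose that $\bX$ is finitely ramified. Call an arc $\xi$ {\it cuspidal} if the orbit of its center is contained in $B$. If $\xi$ is not cuspidal, let $\Pi_\xi$ be the common value of $C((\xi'))$, for the arcs $\xi'$ in its orbit with center outside $B$.

{\it Construction of $X_0$.} Let $\Omega$ be an algebraic closure of $C(X)$, let $v_0\in X(\Omega)$ be the tautological point, and let $\cV$ be its orbit. Every $v\in\cV$ is an embedding of $C(X)$ into $\Omega$, and $\Omega$ is algebraic over its image. Let $G\subset\Aut(\Omega/C)$ be the stabilizer of $\cV$. It contains every automorphism that fixes a vertex of $\cV$, and the stabilizer of $v_0$ is $G_0=\Gal(\Omega/C(X))$. Apply Lemma \ref{graph} with $\rho=|B|$, and put
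$$H=NG_0,\qquad E=\Omega^H\subset C(X).$$
Since $Hv_0=Nv_0$ is finite, $G_0$ has finite index in $H$. Hence $C(X)$ is finite over $E$, and this inclusion defines a finite map $\pi:X\ra X_0$ of smooth projective curves. The subgroup $H$ of $\Gal(\Omega/E)$ is open and has fixed field $E$, so
\begin{equation}\label{galois}
\Gal(\Omega/E)=H\subset G .
\end{equation}

We claim that every non-cuspidal arc $\xi$ satisfies
\begin{equation}\label{incl}
C((\pi\xi))\subset\Pi_\xi .
\end{equation}
Extend $\xi$ to an embedding $z:\Omega\ra\Pi$. It maps $\cV$ isomorphically onto the orbit of $\xi$. Let $\cV'$ be the set of $v\in\cV$ such that $zv$ has its center outside $B$. Every point in the orbit of $\xi(0)$ is within distance $\rho$ of a point outside $B$. Lifting paths, we see that every vertex of $\cV$ is within distance $\rho$ of $\cV'$. Now an element $\gamma\in\Gal(\Pi/\Pi_\xi)$ fixes $zv$ for all $v\in\cV'$. It therefore preserves $z\Omega$, and $z^{-1}\gamma z$ belongs to $\Sigma\subset H$. So $\gamma$ fixes $zE$, which proves \eqref{incl}.

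{\it Construction of $\nu$.} Put $\nu(\xi)=[\Pi_\xi:C((\pi\xi))]$, and $\nu(\xi)=\infty$ if $\xi$ is cuspidal. This number depends only on $\pi(\xi(0))$. Indeed, suppose that $\pi\xi$ and $\pi\xi'$ have the same center. The resulting isomorphism $C((\pi\xi))\ra C((\pi\xi'))$ extends to a continuous automorphism of $\Pi$. Such an automorphism preserves centers and maps orbits to orbits, so it preserves $\nu$. Hence we may assume $\pi\xi=\pi\xi'$. Then $\xi'=zhv_0$ for some $h\in\Gal(\Omega/E)$. By \eqref{galois}, $\xi'$ is in the orbit of $\xi$, and so $\nu(\xi')=\nu(\xi)$.

Thus $\nu$ is a function on $X_0(C)$. It equals $1$ outside $\pi(B)$ and the critical values of $\pi$.

Let $Y_0$ be the normalization of the image of $Y$ in $X_0\times X_0$. Let $y\in Y_0(C)$, and choose an arc $\eta$ on $Y$ whose image $\eta_0$ on $Y_0$ has center $y$. The arcs $\sigma_1\eta$ and $\sigma_2\eta$ are in the same orbit. If they are cuspidal, put $\tilde\nu(y)=\infty$. Otherwise $C((\eta_0))$, being the compositum of $C((\pi\sigma_1\eta))$ and $C((\pi\sigma_2\eta))$, is contained in $\Pi_{\sigma_1\eta}=\Pi_{\sigma_2\eta}$ by \eqref{incl}. Let $\tilde\nu(y)$ be the degree of this inclusion. Then \eqref{orb} is the multiplicativity of degrees.
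\end{proof}

\begin{example}
The passage from $X$ to $X_0$ cannot be avoided. The correspondence $y^2=x^2+1$ on $\bP^1$ covers the translation $z\mapsto z+1$, by $z=x^2$. It is not an orbifold correspondence, since \eqref{orb} would give $\nu(\sqrt n)=2\nu(0)$ for all $n\geq1$.
\end{example}

\section{Fr\'echet symbols of invariants}

In this section we prove that a correspondence with a non-constant invariant on a large open set is finitely ramified. We fix a correspondence $\bX$ over $R$ and a chart $(U,t)$ of $X$, and write $\cM=\cM(U)$.

\subsection{Derivations and symbols}
For $l\geq0$, consider the ring homomorphism
$$T_l:\cO(U)\ra\cM[[z]],\qquad T_l(g)=\sum_{j\geq0}\phi^l\dd^j(g)\,\frac{z^j}{j!}.$$
Derivations of $\cM$ act on $\cM[[z]]$ through the coefficients.

\begin{lemma}\label{der}
Let $v$ be a vector field on $U$, and let $i,n\geq0$. There are unique continuous derivations $v_i$ and $D_{in}$ of $\cM$ which, for all $g\in\cO(U)$, kill $T_l(g)$ for $l\neq i$ and satisfy
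$$v_iT_i(g)=T_i(vg),\qquad D_{in}T_i(g)=z^n\frac{d}{dz}T_i(g).$$
They are compatible with \'etale pull-back, and every $v_i$ commutes with every $D_{ln}$. Moreover
\begin{equation}\label{triang}
D_{in}=n!\,t_{i1}\partial_{in}+\sum_{j>n}c_j\partial_{ij},\qquad c_j\in\cM .
\end{equation}
\end{lemma}

\begin{proof}
The conditions for $g=t$ prescribe the values on all the $t_{lj}$. This defines the derivations and gives \eqref{triang}. Both sides of each condition are derivations in $g$, relative to $T_l$, which kill $R$ and agree on $t$. As $U$ is \'etale over the affine line, they agree for all $g$. The characterization does not mention $t$, so compatibility with \'etale maps follows. Finally, $[v_i,D_{ln}]$ is a continuous derivation that kills every $T_m(t)$, hence is zero.
\end{proof}

The time derivative is $\dd=\sum_ip^iD_{i0}$, and the prolongation of $v$ defined in \cite[\S 5]{pde} is $\sum_ip^iv_i$. The $D_{in}$ with $n\geq1$ are infinitesimal changes of the time variable.

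Let $\epsilon_{in}$ be the map from vector fields on $U$ to $\cM$ given by
$$\epsilon_{in}\Big(g\frac{d}{dt}\Big)=\phi^i\Big(\frac{d^ng}{dt^n}\Big).$$
For fixed $i$ these maps are linearly independent over $\cM$, as one sees by taking $g=1,t,t^2,\ldots$. Let $\cS_i$ be their span, and let $\cS=\bigoplus_i\cS_i$. Thus $\cS_i$ is obtained from the module of linear differential operators on vector fields by extension of scalars along $\phi^i:\cO(U)\ra\cM$. In particular $\cS_i$, and its filtration by order, are independent of $t$ and compatible with \'etale pull-back.

\begin{definition}
The {\it Fr\'echet symbol} of $f\in\cM$ is $\theta_f=(\theta_{f,i})_i\in\cS$, where
$$\theta_{f,i}(v)=v_i(f)=\sum_j\partial_{ij}(f)\,\phi^i\dd^j(vt).$$
\end{definition}

This is the symbol of \cite[\S 5]{pde}, written in a different basis. By the chain rule, the map $v\mapsto\phi^i\dd^j(vt)$ is $t_{i1}^j\epsilon_{ij}$ plus terms of lower order. So $df\mapsto\theta_f$ extends to an isomorphism from $\bigoplus\cM\,dt_{ij}$ onto $\cS$.

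The $D_{ln}$ act on $\cS$ by composition, and Lemma \ref{der} gives
\begin{equation}\label{action}
\begin{gathered}
D_{ln}\theta_f=\theta_{D_{ln}f},\qquad D_{i0}\epsilon_{im}=t_{i1}\epsilon_{i,m+1},\\
D_{ln}\epsilon_{im}=0\quad\text{for }(l,n)\neq(i,0).
\end{gathered}
\end{equation}

\subsection{The operator attached to an invariant}
We assume from now on that $\cM$ contains a non-constant invariant. Let $\cN\subset\cS$ be the $\cM$-span of the symbols of all invariants in $\cM$. The $D_{ln}$ commute with $\sigma_1^*$ and $\sigma_2^*$, so they preserve invariants. Hence they preserve $\cN$.

\begin{lemma}\label{elim}
There is an $i$ such that $\cN\cap\cS_i\neq0$. If
$$\Lambda=\epsilon_{id}+\sum_{m<d}a_m\epsilon_{im}$$
is the monic element of least order in this intersection, then $\partial_{lj}a_m=0$ for all $m$ and all $(l,j)\neq(i,0)$.
\end{lemma}

\begin{proof}
Let $f$ be a non-constant invariant, and choose $i$ with $\theta_{f,i}\neq0$. Consider the elements $D_{i0}^n\theta_f\in\cN$, for $n\geq0$. By \eqref{action}, their components in $\cS_i$ have strictly increasing orders, so they are linearly independent. Their components in the other $\cS_l$ have order at most that of $\theta_{f,l}$, and so stay in a fixed finite dimensional space. Some non-zero linear combination therefore lies in $\cS_i$.

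For $(l,n)\neq(i,0)$, the element $D_{ln}\Lambda=\sum_{m<d}D_{ln}(a_m)\epsilon_{im}$ of $\cN\cap\cS_i$ has order less than $d$. Hence $D_{ln}a_m=0$. Fix $l$ and $m$, and suppose that $j$ is the largest index with $\partial_{lj}a_m\neq0$. Then $D_{lj}a_m\neq0$ by \eqref{triang}, so $(l,j)=(i,0)$.
\end{proof}

We keep this $i$ and this $\Lambda$. The next two lemmas use rigid geometry. Let $J$ be the affinoid space attached to $\cO^r(U)[1/p]$, for some $r\geq i$. If $P$ is a point of $J$ with values in a complete field over $K$, we let $\pi_i(P)$ be the homomorphism $P\circ\phi^i$ on $\cO(\hat U)$. It is a point of $U$, provided that the field is regarded as an $R$-algebra through $\phi^i$, and its $t$-coordinate is $t_{i0}(P)$.

\begin{lemma}\label{descent}
If $a\in\cM$ and $\partial_{lj}a=0$ for all $(l,j)\neq(i,0)$, then $a=\phi^i(b)$ for some $b\in\Frac\cO(\hat U)$.
\end{lemma}

\begin{proof}
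Write $a=g/h$ with $g,h\in\cO^r(U)$, and work over the completion of $\Kb$. The fibers of $\pi_i$ are smooth, because $dt_{i0}$ is part of a basis of differentials. We show that they are connected.

Suppose first that $U$ is the affine line. Then $J$ is a group and $\pi_i=t_{i0}$ is a homomorphism, so the fibers are translates of the kernel. If $\d^l\dd^jt$ is given the weight $p^l$, then $t_{i0}$ is a weighted homogeneous polynomial. The kernel is therefore stable under weighted scaling by any $\lambda$ with $|\lambda|\leq1$. So each of its points is joined to the origin by the image of a closed disc, and the kernel is connected.

For general $U$, note that $t_{i0}\equiv t^{p^i}$ modulo $p$. Thus a fiber $Z$ for the affine line lies over a single residue disc. By \eqref{etale}, its preimage in $J$ is a disjoint union of copies of $Z$, one for each residue disc of $U$ above that one. Since $\pi_i$ reduces to a power of Frobenius, which is injective on points, these copies are fibers of $\pi_i$. This proves connectedness.

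The differential of $a$ vanishes along the fibers. Hence $a$ is constant on every fiber on which $h$ is not identically zero.

Give the variables $\d^l\dd^jt$, $l+j\geq1$, values in $R$ such that the resulting homomorphism $s:\cO^r(U)\ra\cO(\hat U)$ has $s(h)\neq0$. The endomorphism $s\circ\phi^i$ of $\cO(\hat U)$ lifts the $p^i$-th power map, so it is finite and flat of degree $p^i$. Let $b$ be $p^{-i}$ times the trace of $s(g)/s(h)$ with respect to it. For all but finitely many points $x$, the value $b(x)$ is the average of $p^i$ values of $a$ on the fiber $\pi_i^{-1}(x)$. So $a=\phi^i(b)$ on a Zariski dense open subset of $J$, and hence in $\cM$.
\end{proof}

\begin{lemma}\label{order}
If $\bX$ has an infinite orbit, then $d\geq1$.
\end{lemma}

\begin{proof}
Suppose that $d=0$. Then $\Lambda$ is the symbol of $t_{i0}$, so
\begin{equation}\label{dt}
dt_{i0}=\sum_mc_m\,df_m
\end{equation}
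for finitely many invariants $f_m$ and some $c_m\in\cM$. Choose $r$ so that all of these lie in $\Frac\cO^r(U)$. Let $C$ be a complete algebraically closed field containing $\Frac\cO^r(U)$ with its $p$-adic valuation. Call a point of $J(C)$ {\it generic} if its reduction lies over the generic point of the special fiber of $J^r(U)$. No non-zero element of $\cO^r(U)$ vanishes at a generic point, and the tautological point $P_0$ is generic.

On each component of $Y$ choose a chart $V$ on which $\sigma_1,\sigma_2$ are \'etale with image in $U$. Let $\mathcal E$ be the class of $P_0$ for the equivalence relation generated by $\sigma_1(Q)\sim\sigma_2(Q)$, where $Q$ runs through the $C$-points of the spaces $J^r(V)$. The maps $J^r(V)\ra J^r(U)$ are \'etale, so all points of $\mathcal E$ are generic. The $f_m$ are therefore defined and constant on $\mathcal E$.

Write $f_m=g_m/h_m$. Then $\mathcal E$ lies in the closed subspace of $J_C$ given by the equations $g_m=f_m(P_0)h_m$. This affinoid has finitely many irreducible components. On a reduced component meeting $\mathcal E$, none of the denominators in \eqref{dt} vanishes identically, and the $f_m$ are constant. By \eqref{dt}, $t_{i0}$ is constant on that component. It follows that $\pi_i(\mathcal E)$ is finite.

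On the other hand, $\pi_i(\mathcal E)$ contains the whole orbit of $\pi_i(P_0)$. Indeed, let $P\in\mathcal E$, and let $y\in Y(C)$ satisfy $\sigma_a(y)=\pi_i(P)$. Then $y$ reduces to a generic point of $Y_k$, so it lies in one of the $\hat V$. The relative Frobenius of an \'etale map is an isomorphism, so \eqref{etale} remains true when the projections to $\hat U$ and $\hat V$ are replaced by $\pi_i$. Hence there is a $Q$ with $\sigma_a(Q)=P$ and $\pi_i(Q)=y$, and both $\sigma_1(y)$ and $\sigma_2(y)$ belong to $\pi_i(\mathcal E)$.

Since $\pi_i(P_0)$ lies over the generic point of $X$, this contradicts the hypothesis.
\end{proof}

\begin{proposition}\label{operator}
Suppose that $\bX$ has an infinite orbit and that $\cM$ contains a non-constant invariant. Then there is a linear differential operator on vector fields
$$L\Big(g\frac d{dt}\Big)=\frac{d^dg}{dt^d}+\sum_{m<d}b_m\frac{d^mg}{dt^m},\qquad d\geq1,\quad b_m\in\Frac\cO(\hat U),$$
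such that $\sigma_1^*L$ and $\sigma_2^*L$ are proportional on each component of $Y$.
\end{proposition}

\begin{proof}
By Lemmas \ref{elim}, \ref{descent} and \ref{order}, we have $\Lambda=\phi^i\circ L$ for an operator $L$ of this form. Let $V$ be a chart as in the last proof. The space $\cN$ is spanned by symbols of invariants, so $\sigma_1^*\cN$ and $\sigma_2^*\cN$ span the same space over $\cM(V)$. Intersections of subspaces commute with extension of the field of scalars. Hence the elements of this space that lie in the $i$-th summand and have order at most $d$ form a line. This line contains both $\sigma_1^*\Lambda$ and $\sigma_2^*\Lambda$. As $\phi^i$ is injective, $\sigma_1^*L$ and $\sigma_2^*L$ have the same monic form in any coordinate on $V$.
\end{proof}

\subsection{Continuation along orbits}
For $x\in X(k)$, the completed local ring of $X$ at $x$ is a power series ring $R[[s]]$. Let $\cF_x$ be its fraction field. By Weierstrass preparation, an element of $\cF_x$ is a meromorphic function with finitely many poles on the residue disc of $x$. In particular it has a Laurent expansion at every point of $X(\Kb)$ in this disc.

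The $p$-adic completion of $\cF_x$ is $\hat\cF_x=R((s))\wh[1/p]$. It contains the $p$-adic completion of the function field of $X$, and hence contains $\Frac\cO(\hat U)$. We say that $L$ is {\it meromorphic at $x$} if all the $b_m$ lie in $\cF_x$. This holds for $x\in U(k)$. The condition is unchanged if the monic form of $L$ is written in another rational coordinate.

\begin{lemma}\label{cont}
The operator $L$ is meromorphic at every point of $X(k)$ whose orbit meets $U(k)$.
\end{lemma}

\begin{proof}
Let $y\in Y(k)$. By symmetry, it is enough to show that if $L$ is meromorphic at $\sigma_1(y)$, then it is meromorphic at $x=\sigma_2(y)$. By Proposition \ref{operator}, the elements $\sigma_2^*b_m$ of $\hat\cF_y$ lie in $\cF_y$. The completed local ring at $y$ is finite and free over the one at $x$, with a basis containing $1$. This is also a basis of $\cF_y$ over $\cF_x$, and of $\hat\cF_y$ over $\hat\cF_x$. So $\cF_y\cap\hat\cF_x=\cF_x$, and $b_m\in\cF_x$.
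\end{proof}

\begin{theorem}\label{local}
Let $\bX$ be a correspondence over $R$. If a large open subset of $X$ carries a non-constant invariant meromorphic $\D$-function, then $\bX_{\Kb}$ is finitely ramified.
\end{theorem}

\begin{proof}
Put $C=\Kb$. If the orbit of $\xi(0)$ contains no branch point, then the field $C((\xi))$ is constant along the orbit of $\xi$. We put into $B$ all finite orbits that contain a branch point. It remains to treat the finitely many infinite orbits $\mathfrak o\subset X(C)$ that contain one.

If there is such an $\mathfrak o$, apply Proposition \ref{operator} to a large chart $U$. By Lemma \ref{cont}, $L$ is meromorphic on every residue disc meeting $\mathfrak o$. Call a point of $\mathfrak o$ {\it singular} if the monic form of $L$, in a local parameter at that point, has a coefficient with a pole. Only finitely many singular points reduce into $U$. There are finitely many other residue discs, and each contains finitely many singular points. We add all singular points to $B$.

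An arc $\xi$ with center in $\mathfrak o$ pulls $L$ back to an operator of order $d$ on the space $\Pi\,d/du$ of Puiseux vector fields. Its kernel $\mathfrak g$ has dimension at most $d$ over $C$. The proportionality in Proposition \ref{operator} holds in the fields $\cF_y$, hence for the Laurent expansions. So $\mathfrak g$ is the same for all arcs in the orbit of $\xi$.

Let $\xi$ and $\xi'$ be two arcs of this orbit with non-singular centers, and write $C((\xi))=C((s))$ and $C((\xi'))=C((s'))$. At a non-singular point there are $d$ independent power series solutions, with arbitrary initial conditions. Therefore $\mathfrak g\subset C[[s']]\,d/ds'$. Also, since $d\geq1$, the space $\mathfrak g$ contains a vector field $g(s)\,d/ds$ with $g\in C[[s]]^\times$. Changing the uniformizer $s$, we may assume that this field is $d/ds$. We conclude that
$$\frac{ds'}{ds}=h(s')\qquad\text{for some }h\in C[[s']].$$
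The valuation of the left side is that of $s'/s$, which is smaller than that of $s'$. Hence $h(0)\neq0$. Then $s=\int ds'/h(s')$ is a uniformizer of $C((s'))$, and $C((\xi))=C((\xi'))$.
\end{proof}

\section{Spherical and flat correspondences}

In this section and the next we construct invariants for orbifold correspondences over $\Qb\subset\bC$. We begin with a reduction that is common to all three geometries.

\begin{definition}
A correspondence over $\Qb$ {\it has a pencil} if there are a number field of definition $F$, a dense open set $U$ and a weight $0\neq w\in W_+$ such that, at almost all places of $F$, $U$ carries two $R$-linearly independent invariant $\d$-sections of weight $w$.
\end{definition}

The choice of $F$ does not matter. Indeed, almost every place extends to a given finite extension, and $U$ can be replaced by the intersection of its conjugates. We shall always take $F$ Galois over $\bQ$, and large enough for the data at hand. We then put
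$$n=[F:\bQ],\qquad\varphi=\phi^n ,$$
so that $\varphi$ fixes $\wp(F)$ for every place $\wp$.

Let $X'\ra X$ be a finite Galois cover. The {\it lifted correspondence} $\bX'$ on $X'$ is defined by taking for $Y'$ the disjoint union of the graphs of the deck transformations and the normalization of $X'\times_{X,\sigma_1}Y\times_{\sigma_2,X}X'$.

\begin{lemma}\label{transfer}
The following hold:
\begin{enumerate}
\item[1)] If $\bX$ covers a correspondence that has a pencil, then $\bX$ has a pencil.
\item[2)] If a lifted correspondence $\bX'$ has a pencil, then so does $\bX$.
\item[3)] The two sections of a pencil can be chosen independent modulo $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
At almost all places, all the maps involved are generically \'etale on the special fiber. For 1), pull the sections back to an open set on which $\pi$ is \'etale.

For 2), we may assume that the open set in $X'$ is the preimage of an open set $U\subset X$ over which the cover is \'etale. By \eqref{etale}, sections fixed by the deck transformations descend to $U$. Their invariance can be checked after pull-back from $Y$ to $Y'$.

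For 3), consider all sections, of the given order, lying in the $K$-plane spanned by the two given ones. They are invariant. They form a $p$-adically separated submodule of the plane, which is free of rank two because $R$ is complete. A basis of it is independent modulo $p$.
\end{proof}

Now let $\bX$ be an orbifold correspondence over $\Qb$, with the uniformization $(\bS,\Gamma,\tau_j)$ given by Lemma \ref{unif}. A normal subgroup $\Gamma'\subset\Gamma$ of finite index defines a Galois cover $X'\ra X$. It is branched only over algebraic points, so it is defined over $\Qb$, and so is the open set $\Gamma'\backslash\bS\subset X'$. Each component of $Y'$ is the compactification of a quotient $\Gamma''\backslash\bS$, with its two maps induced by the identity and by an element of the group $\Delta$ generated by $\Gamma$ and the $\tau_j$.

\begin{proposition}\label{flat}
If $\bS$ is $\bP^1(\bC)$ or $\bC$, then $\bX$ has a pencil.
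\end{proposition}

\begin{proof}
Let $\Gamma'$ be trivial in the first case, and the group of translations in $\Gamma$ in the second. By Lemma \ref{transfer} it suffices to treat $\bX'$.

Suppose that $\Gamma'$ is trivial. Then $X'=\bP^1$, with a coordinate $z$ defined over $F$, and $Y'$ is a union of graphs of elements $g\in PGL_2(F)$. Put $z_m=\varphi^m(z)$. We have $\varphi^m(g(z))=g(z_m)$ and
$$(g(z_0)-g(z_m))^2=g'(z_0)g'(z_m)(z_0-z_m)^2 .$$
So the sections $f_m=(z_0-z_m)^2(dz)^{-1-\varphi^m}$ on the affine line are invariant. The sections $f_1^{1+\varphi^2}$ and $f_2^{1+\varphi}$ have the same weight, and their ratio
\begin{equation}\label{cross}
\frac{f_2^{1+\varphi}}{f_1^{1+\varphi^2}}=\left(\frac{(z_0-z_2)(z_1-z_3)}{(z_0-z_1)(z_2-z_3)}\right)^2
\end{equation}
is not constant.

Suppose now that $\Gamma'$ is not trivial. Then $G=\Gamma'\backslash\bC$ is $\bG_m$ or an elliptic curve over $F$. Let $\omega\neq0$ be an invariant differential on $G$, and let $U\subset G$ be a dense affine open set. Each component of $Y'$ is induced by an affine map of $\bC$, so on it
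$$\sigma_2^*\omega=a\,\sigma_1^*\omega,\qquad a\in F^\times .$$
We may assume that each component has an $F$-point $y$ at which both maps are \'etale with image in $U$.

At almost all places, $G$ is a smooth group over the ring $R^\varphi$ of elements fixed by $\varphi$, whose residue field is $\bF_{p^n}$. Let $h(x)=\sum h_mx^m\in\bZ[x]$ be a monic polynomial that kills the Frobenius endomorphism of the reduction. Let $P$ be the tautological point of $G$ with values in $\cO(U)$. The point $\sum h_m\varphi^m(P)$, with values in some $\cO^r_p(U)$, is zero modulo $p$. So we can form its formal logarithm
$$\psi=\log_G\Big(\sum_mh_m\varphi^m(P)\Big)\in\cO^r_p(U),\qquad d\psi=\sum_mh_m\,\varphi^{m*}\omega .$$
Since $\varphi(a)=a$, the function $\sigma_2^*\psi-a\sigma_1^*\psi$ has zero differential and is a constant. Evaluation at $y$ shows that this constant lies in $R^\varphi$. Therefore $\chi=\varphi(\psi)-\psi$ satisfies $\sigma_2^*\chi=a\sigma_1^*\chi$, and so does $\varphi(\chi)$. It follows that
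$$\chi\,\omega^{-1}\qquad\text{and}\qquad\varphi(\chi)\,\omega^{-1}$$
are invariant sections of weight $1$. They are independent, because the forms $\varphi^{m*}\omega$ are independent, and the largest $m$ occurring in $d\chi$ and in $d\varphi(\chi)$ is $\deg h+1$ and $\deg h+2$ respectively.
\end{proof}

\section{Hyperbolic correspondences}

In this section we treat the case $\bS=\bH$. The coordinate $z$ is no longer algebraic, and we recover the cross ratio \eqref{cross} from the Hodge filtration of a family of abelian varieties. We keep the notation of \S 5, and assume that $\bX$ has an infinite orbit.

\subsection{An abelian scheme}

\begin{lemma}\label{family}
One can choose $\Gamma'$, and replace the components of $Y'$ by finite covers, so that the following exist over $\Qb$ on $S=\Gamma'\backslash\bH$:
\begin{enumerate}
\item[1)] an abelian scheme $A/S$, with an action of an order $\mathfrak D$ in a semisimple $\bQ$-algebra;
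\item[2)] a $\mathfrak D$-linear isogeny $\sigma_1^*A\ra\sigma_2^*A$ over the preimage of $S$ in $Y'$;
\item[3)] an idempotent $\mathbf e\in\mathfrak D\otimes\Qb$ such that $\cH=\mathbf eH^1_{dR}(A/S)$ has rank two, its Hodge subbundle $\cL$ has rank one, and the Kodaira--Spencer map $\cL\ra(\cH/\cL)\otimes\Omega_S$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\Delta$ commensurates $\Gamma$, and contains it with infinite index because there is an infinite orbit. By Margulis' theorem, a lattice of infinite index in its commensurator is arithmetic \cite[Ch.\ IX]{margulis}. So there are a totally real field $F_0$ and a quaternion algebra $\mathsf B$ over $F_0$, split at exactly one real place, with the following properties. After conjugation, $\Gamma$ is commensurable with the image of the norm one units of a maximal order $\mathfrak B\subset\mathsf B$. Its commensurator is the image of the elements of $\mathsf B^\times$ with positive norm at the split place \cite[Ch.\ 8]{mr}. We take $\Gamma'$ inside the image of the principal congruence subgroup of level $3$. That subgroup is torsion free, so we may regard $\Gamma'$ as a subgroup of $\mathsf B^\times$.

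We now use Shimura's construction; cf.\ \cite[\S 6]{deligne} and \cite[\S 2]{carayol}. Choose a totally imaginary quadratic extension $E_0/F_0$ and a CM type, and put $\mathfrak D=\mathfrak B\otimes_{\cO_{F_0}}\cO_{E_0}$. Then $\mathfrak D\otimes\bR$ is the product of the algebras $\mathsf B_\iota\otimes_\bR\bC$ over the real places $\iota$ of $F_0$. For $z\in\bH$, let $j_z\in SL_2(\bR)$ be the usual complex structure attached to $z$. Let $J_z$ be left multiplication by $j_z\otimes1$ on the split factor, and by $1\otimes\sqrt{-1}$ on the others. The $J_z$ are polarized by one rational alternating form, which is invariant under the elements of $\mathsf B$ of norm one. So the tori
$$A_z=(\mathfrak D\otimes\bR,J_z)/\mathfrak D$$
form a polarized family over $S$. It is an abelian scheme by Borel's algebraicity theorem \cite{borel}, and $\mathfrak D$ acts on it by right multiplication.

A component $\Gamma''\backslash\bH$ of $Y'$ is induced by some $b\in\mathfrak B$. Replacing $\Gamma''$ by a subgroup of index at most two, we have $b\Gamma''b^{-1}\subset\Gamma'$ in $\mathsf B^\times$. Left multiplication by $b$ gives isogenies $A_z\ra A_{bz}$, which descend to this component. Analytic homomorphisms of abelian schemes over a smooth complex variety are algebraic \cite[4.4.3]{hodge}. This gives 1) and 2) over $\bC$.

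The algebra $\mathfrak D\otimes\Qb$ is a product of copies of $M_2(\Qb)$. Let $\mathbf e$ be a primitive idempotent in a factor lying over the split place. The corresponding part of the homology of $A_z$ is $\bC^2$, with $J_z$ acting as $j_z$. Its period map is the inclusion $\bH\subset\bP^1(\bC)$, which is \'etale. This gives 3) over $\bC$.

Finally, the curves are defined over $\Qb$. The remaining data, and the inverse of the Kodaira--Spencer map, are defined after base change to a finitely generated $\Qb$-subalgebra of $\bC$. We specialize at a maximal ideal of this algebra.
\end{proof}

\subsection{The crystalline cross ratio}
We use the following form of the functoriality of crystalline cohomology \cite{bo}. Let $\mathcal A$ be the $p$-adic completion of a smooth $R$-algebra, and let $A_1,A_2$ be abelian schemes over $\mathcal A$. A homomorphism $A_1\ra A_2$ over $\mathcal A/p$ induces a horizontal map $H^1_{dR}(A_2/\mathcal A)\ra H^1_{dR}(A_1/\mathcal A)$. This is compatible with composition and base change, and is the usual map when the homomorphism lifts.

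\begin{proposition}\label{hyp}
If $\bS=\bH$ and $\bX$ has an infinite orbit, then $\bX$ has a pencil.
\end{proposition}

\begin{proof}
Covering the components of $Y'$ does not affect invariance. So, by Lemma \ref{transfer}, it suffices to construct invariant sections on $S$. At almost all places the data of Lemma \ref{family} extend over $R$, and the isogenies have degree prime to $p$.

Let $(U,t)$ be a chart of $S$. The reduction of $\varphi^m:\cO(U)\ra\cO_p^{mn}(U)$ is the $p^{mn}$-th power map. So the relative Frobenius is an isogeny from $A$ to $\varphi^{m*}A$ over $\cO_p^{mn}(U)/p$. It commutes with $\mathfrak D$, and $\varphi$ fixes the coefficients of $\mathbf e$. We obtain horizontal isomorphisms
$$\Phi_m:\varphi^{m*}\cH\ra\cH\quad\text{over }\cO_p^{mn}(U)[1/p],\qquad\Phi_{l+m}=\Phi_l\circ\varphi^{l*}\Phi_m .$$

Let $\mathbf n_0$ be the nilpotent endomorphism $\cH\ra\cH/\cL\ra\cL\subset\cH$, in which the second arrow is the inverse of the Kodaira--Spencer map evaluated on $d/dt$. Put
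$$\mathbf n_m=\Phi_m\circ\varphi^{m*}(\mathbf n_0)\circ\Phi_m^{-1},\qquad f_m=\tr(\mathbf n_0\mathbf n_m)\,(dt)^{-1-\varphi^m}.$$
Replacing $t$ by $s$ multiplies $\mathbf n_0$ by $ds/dt$. Hence, after multiplication by a power of $p$, the expression $f_m$ is a $\d$-section on $S$. The isogeny in Lemma \ref{family} induces an isomorphism $\sigma_2^*\cH\simeq\sigma_1^*\cH$ respecting $\cL$, the connection and the $\Phi_m$. So $f_m$ is invariant.

It remains to show that $f_1^{1+\varphi^2}$ and $f_2^{1+\varphi}$ are independent. We may assume that $t$ vanishes at an $R$-point of $U$, and we expand at that point in the independent variables $t_i=\phi^i(t)$. Over $K[[t_0]]$ the bundle $\cH$ has a horizontal basis, in which $\cL$ is spanned by a vector $(z_0,1)$. The series $z_0$ is not constant, by 3) of Lemma \ref{family}. In this basis and its pull-back, $\Phi_m$ has a constant invertible matrix. So the image of $\mathbf n_m$ is spanned by $(z_m,1)$, where $z_m\in K((t_{mn}))$ is not constant, and
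$$\mathbf n_m=c_m\begin{pmatrix}z_m&-z_m^2\\1&-z_m\end{pmatrix},\qquad c_m\neq0 .$$
By the relation between the $\Phi_m$,
$$\varphi^l\big(\tr(\mathbf n_0\mathbf n_m)\big)=\tr(\mathbf n_l\mathbf n_{l+m})=-c_lc_{l+m}(z_l-z_{l+m})^2 .$$
The factors $c_m$ cancel in the ratio of our two sections, which is therefore given by \eqref{cross}. As $z_0,\ldots,z_3$ are non-constant series in different variables, this ratio is not constant.
\end{proof}

\section{Correspondences over number fields}

In this section we combine the preceding results, and add two complements.

\begin{proof}[Proof of Theorem \ref{main}]
Assume 1). By Lemma \ref{unif} and Theorem \ref{class}, $\bX_\bC$ is finitely ramified. By Remark \ref{field}, so is $\bX_{\Qb}$. By Theorem \ref{class} again, $\bX_{\Qb}$ covers an orbifold correspondence $\bX_0$ over $\Qb$, which has an infinite orbit. By Propositions \ref{flat} and \ref{hyp}, $\bX_0$ has a pencil. Lemma \ref{transfer} now gives 2).

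Assertion 2) implies 3) by Lemma \ref{good}, and 3) implies 4) by Lemma \ref{secfun}.

Assume 4), and extend the place to an embedding $\Qb\ra\Kb$. By Theorem \ref{local} and Remark \ref{field}, $\bX_{\Qb}$ is finitely ramified. So it covers an orbifold correspondence, whose base change to $\bC$ has an analytic uniformization by Lemma \ref{unif}. This is 1).
\end{proof}

When the two degrees differ, as for a rational map of degree at least two, no condition on the singularities of the invariant is needed.

\begin{corollary}\label{unequal}
Let $\bX$ be as in Theorem {\rm\ref{main}}, and suppose that $\deg\sigma_1\neq\deg\sigma_2$ on some geometric component of $Y$. Then for all places $\wp$ outside a finite set the following holds. If any chart of $X_\wp$ carries a non-constant invariant meromorphic $\D$-function, then the conditions of Theorem {\rm\ref{main}} are satisfied.
\end{corollary}

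\begin{proof}
By the last paragraph of the preceding proof, it suffices to show that at almost all places every chart is large. Let $d_1>d_2$, say, be the two degrees on the given component, and let $\rho$ be the degree of the ramification divisor of $\sigma_1$ on it. At a place of good reduction, a finite orbit $\mathfrak o\subset X(k)$ has the same preimage under both maps. Hence
$$d_1|\mathfrak o|-\rho\leq d_2|\mathfrak o|,$$
and $|\mathfrak o|\leq\rho$. On the other hand, at almost all places, each infinite orbit through a branch point has more than $\rho$ points with distinct reductions. The $\sigma_a$ are finite and flat, so the reduction of an orbit is a full orbit. This reduction is therefore infinite, and meets every chart.
\end{proof}

\begin{remark}
If $f$ is an invariant section of weight $0\neq w\in W_+$ and $\lambda\in R$, then
$$(\dd t)^w=\lambda f_t(t,\d t,\ldots,\d^rt)$$
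is an evolution equation, of order one in time, which is independent of the coordinate and preserved by the correspondence. For the sections $\chi\,\omega^{-1}$ of \S 5, it equates the Kolchin logarithmic derivative with a $\d$-character, and so belongs to the class of flows studied in \cite{pde}. By Theorem \ref{main}, a correspondence with an infinite orbit carries an equation of this kind with $f\neq0$, at a good place, if and only if it covers a spherical, flat, or hyperbolic one.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ban} D. Banerjee, {\it Differential modular forms on Shimura curves over totally real fields}, J. Number Theory {\bf 135} (2014).

\bibitem{bansa} D. Banerjee and A. Saha, {\it Differential modular forms over totally real fields of non zero integral weights}, arXiv:1806.00191.

\bibitem{bb} M. Barcau and A. Buium, {\it Siegel differential modular forms}, Int. Math. Res. Not. (2002), no. 28, 1457--1503.

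\bibitem{bo} P. Berthelot and A. Ogus, {\it Notes on Crystalline Cohomology}, Princeton Univ. Press, 1978.

\bibitem{borel} A. Borel, {\it Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J. Differential Geom. {\bf 6} (1972), 543--560.

\bibitem{char} A. Buium, {\it Differential characters of abelian varieties over $p$-adic fields}, Invent. Math. {\bf 122} (1995), 309--340.

\bibitem{difmod} A. Buium, {\it Differential modular forms}, J. Reine Angew. Math. {\bf 520} (2000), 95--167.

\bibitem{book} A. Buium, {\it Arithmetic Differential Equations}, Math. Surveys Monogr. 118, Amer. Math. Soc., 2005.

\bibitem{forms} A. Buium, {\it Complex dynamics and invariant forms mod $p$}, arXiv:math/0505037.

\bibitem{smf} A. Buium, {\it Correspondences, Fermat quotients, and uniformization}, S\'emin. Congr. {\bf 13} (2006), 79--89.

\bibitem{calc} A. Buium, {\it Differential calculus with integers}, arXiv:1308.5194.

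\bibitem{pde} A. Buium and S. R. Simanca, {\it Arithmetic partial differential equations}, arXiv preprint, May 2006.

\bibitem{pde2} A. Buium and S. R. Simanca, {\it Arithmetic partial differential equations, II: modular curves}, arXiv:0804.4856.

\bibitem{bv} A. Buium and A. Vasiu, {\it The $\delta$-invariant theory of Hecke correspondences on $\mathcal A_g$}, arXiv:2208.00286.

\bibitem{bz} A. Buium and K. Zimmerman, {\it Differential orbit spaces of discrete dynamical systems}, J. Reine Angew. Math. {\bf 580} (2005), 201--230.

\bibitem{carayol} H. Carayol, {\it Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. {\bf 59} (1986), 151--230.

\bibitem{casale} G. Casale, {\it Enveloppe galoisienne d'une application rationnelle de $\bP^1$}, Publ. Mat. {\bf 50} (2006), 191--202.

\bibitem{deligne} P. Deligne, {\it Travaux de Shimura}, S\'eminaire Bourbaki, Exp. 389, Lecture Notes in Math. 244, Springer, 1971, 123--165.

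\bibitem{hodge} P. Deligne, {\it Th\'eorie de Hodge, II}, Publ. Math. IH\'ES {\bf 40} (1971), 5--57.

\bibitem{kr} R. Krishnamoorthy, {\it Correspondences without a core}, Algebra Number Theory {\bf 12} (2018), 1173--1214.

\bibitem{mr} C. Maclachlan and A. W. Reid, {\it The Arithmetic of Hyperbolic $3$-Manifolds}, Grad. Texts in Math. 219, Springer, 2003.

\bibitem{margulis} G. A. Margulis, {\it Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.

\bibitem{saha} A. Saha, {\it Invariant forms for correspondences of curves}, arXiv:1203.1108.

\bibitem{thurston} W. P. Thurston, {\it The Geometry and Topology of Three-Manifolds}, lecture notes, Princeton University, 1980.

\bibitem{trof} V. I. Trofimov, {\it Automorphisms of graphs and a characterization of lattices}, Math. USSR-Izv. {\bf 22} (1984), 379--391.

\end{thebibliography}

\end{document}
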